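# The amoeba of a quasi-periodic dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The phase diagram of a doubly periodic bipartite dimer model is the amoeba of a Harnack curve, and its surface tension solves $\det D^2\sigma=\pi^2$ away from finitely many slopes. We show that this structure survives an incommensurate modulation of the weights of any strength. The graph is a periodic planar bipartite graph, the modulation is an arbitrary $C^2$ function of one phase, and the frequency lies in an explicit set of full measure.

The Monge–Ampère measure of the surface tension is $\pi^2$ times Lebesgue measure plus point masses on the frequency module. The amoebas of the periodic approximants converge to a set of maximal area. On this set the height change around the torus is asymptotically discrete Gaussian, with the same universal stiffness as in the periodic case. The proof uses no small parameter. It combines the Harnack property of the approximants with Hölder continuity in the frequency and a quantitative Lieb–Schultz–Mattis argument.

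## 1 Introduction

### 1.1 Preface

Kenyon–Okounkov–Sheffield [KOS06] proved that the spectral curve of a doubly periodic bipartite dimer model is a Harnack curve. Its amoeba is the phase diagram: interior points give rough phases, and bounded holes give smooth phases. The area of the amoeba is $\pi^2$ times that of the Newton polygon, whatever the weights. Equivalently, the surface tension satisfies $\det D^2\sigma=\pi^2$ away from the integer slopes.

Much of the theory of limit shapes rests on this fact [KO07, ADPZ20]. For the $k\times\ell$-periodic Aztec diamond, Berggren–Borodin [BB23] showed that the rough region is homeomorphic to the amoeba, with one smooth region for each of its $(k-1)(\ell-1)$ holes.

We ask what remains of this picture when the period becomes irrational. The genus of the periodic approximants then tends to infinity. If small holes came to occupy a positive fraction of the amoeba, only the inequality $\det D^2\sigma\ge\pi^2$ would survive. One might expect such a change at strong coupling, by analogy with the almost Mathieu operator, which loses its absolutely continuous spectrum there.

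Quasi-periodic dimer models have been solved when the weights are Fock's weights, built from theta functions of a curve of finite genus [BCT21, BBS24, BB24, BdT24]. These form finite-dimensional families. We treat general one-frequency weights and prove that the Monge–Ampère equation holds at every coupling.

### 1.2 The quasi-periodic dimer model

Let $G$ be a $\mathbb Z^2$-periodic planar bipartite graph with Newton polygon $N$. For each edge $e$ of a fundamental domain fix a real function $V_e\in C^2(\mathbb T)$, where $\mathbb T=\mathbb R/\mathbb Z$. Given a frequency $\alpha\in\mathbb R^2$ and a phase $\theta\in\mathbb T$, give the edge $e+y$ the weight
$$\exp V_e(\theta+\alpha\cdot y),\qquad y\in\mathbb Z^2. \tag{1.1}$$
Constant functions $V_e$ give all doubly periodic models, including those of [BB23].

Write $\|\cdot\|$ for the distance to $\mathbb Z^2$. We assume that for every $\epsilon>0$ there is $c_\epsilon>0$ such that
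$$\|k\alpha\|\ge c_\epsilon\, k^{-1/2-\epsilon},\qquad k\ge1. \tag{1.2}$$
This holds for almost every $\alpha$. It also holds whenever $1,\alpha_1,\alpha_2$ are algebraic and linearly independent over $\mathbb Q$ [Sch70].

The *frequency module* is the dense group $\Gamma=\mathbb Z\alpha+\mathbb Z^2$. The *label* of $s=k\alpha+n\in\Gamma$ is $k(s)=k$.

### 1.3 Main results

Let $\sigma$ be the surface tension, and let $|X|$ denote the area of a set $X$.

**Theorem 1.1** (Theorem 4.3). *In the interior of $N$, in the sense of Alexandrov,*
$$\det D^2\sigma=\pi^2+\sum_{s\in\Gamma}a_s\delta_s,\qquad a_s\ge0 .$$
*On compact sets, the total mass of the atoms with $|k(s)|>K$ decays polynomially in $K$.*

Thus the density is the universal constant $\pi^2$, there is no singular continuous part, and the atoms obey a gap labelling rule. In the plane of magnetic fields, $a_s$ is the area of the convex hole $\partial\sigma(s)$. Removing these holes from the non-frozen fields leaves a set $\mathcal A$, which we call the *amoeba*. Its area is exactly $\pi^2|N|$.

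The model is placed on a torus by replacing $\alpha$ with a rational approximant. The amoeba then governs the fluctuations.

**Theorem 1.2** (Theorem 4.4). *For fields in $\mathcal A$, the height change on approximant tori of bounded shape is asymptotically a discrete Gaussian whose quadratic form has determinant $\pi^2$. The convergence holds in measure with respect to the field. For fields in the interior of a hole, the height change is asymptotically deterministic.*

These statements cover weights far from the periodic ones. Proposition 4.5 gives potentials $\lambda V$ for which the holes with non-zero labels have total area at least of order $\lambda^2$.

We do not prove that every label produces a hole. Nor do we prove convergence of local statistics or of the full height field. The restriction to one phase is essential to the method.

### 1.4 Counting holes

Consider an approximant whose fundamental domain has diameter about $T$. Its amoeba has room for about $T^2$ holes. We prove two estimates, each up to small powers of $T$.

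1. Its free energy is within $T^{-12/7}$ of the quasi-periodic one. A hole of much larger area therefore persists in the next approximant.
2. A hole containing a disc of radius about $1/T$ has a label of size at most $T^{3/2}$. So there are at most about $T^{3/2}$ such holes.

Since $3/2<12/7$, nearly all of the area outside the amoeba lies in holes that persist. This rules out the accumulation of small holes described above.

### 1.5 Connections with previous work

Weighing the number of gaps of an approximant against continuity in the frequency is the strategy of Avron–van Mouche–Simon [AMS90] and Last [Las94] for the almost Mathieu operator. The Kasteleyn operator is not normal, and we replace their spectral estimates with positivity of the dimer measure.

The observable used in Section 6 is the twist of Lieb–Schultz–Mattis [LSM61], in the form used by Resta [Res98]. Reading a label as a pumped charge goes back to Thouless [Tho83]; see [EHPG21] for quasicrystals. Extracting double-dimer loop statistics from two Kasteleyn matrices follows Kenyon [Ken14].

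For finite genus, the Monge–Ampère equation without periodicity appears in [Kri13, BBS24]. For periodic weights, the discrete Gaussian law of the height change was proved in [BdT09, KSW16]. Weak quasi-periodic perturbations of the Ising model were analyzed by renormalization in [GM24].

### Outline of the paper

Section 2 defines the surface tension. Section 3 describes the approximants and their spectral curves. Section 4 proves the main results assuming Propositions 4.1 and 4.2, which are proved in Sections 5 and 6.

## 2 The model

### 2.1 Height functions

We take $G=(\mathcal B,\mathcal W,E)$ to be connected and locally finite, with straight edges and bounded faces. We assume that every edge of $G/\mathbb Z^2$ lies in a perfect matching. Let $E_1$ be the set of edges whose white endpoint lies in $[0,1)^2$.

Fix a periodic matching $M_0$. Let $f_e^\pm$ be the faces to the left and right of $e$, oriented from white to black. For a real function $u$ on the faces set
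$$p_e(u)=1_{e\in M_0}+u(f_e^+)-u(f_e^-).$$
We call $u$ *admissible* if $p(u)\ge0$. Modulo constants, admissible functions correspond to fractional matchings. The integer-valued ones are the height functions $h_M$ of matchings $M$. Admissibility is preserved by convex combinations, maxima, minima and integer parts.

Suppose that $p(u)$ is invariant under a sublattice $\Lambda$ of index $q$. Then $u(f+y)=u(f)+s\cdot y$ for $y\in\Lambda$, where the *slope* is
$$s=\frac1q\sum_{e\in E/\Lambda}\big(p_e(u)-1_{e\in M_0}\big)\,d(e),\qquad d(wb)=x(b)-x(w). \tag{2.1}$$
Here $x(v)=Jv$, where $J$ is the appropriate quarter turn. The Newton polygon $N$ is the set of slopes of $\mathbb Z^2$-periodic fractional matchings. We assume that its interior $N^\circ$ is non-empty.

### 2.2 The surface tension

Let $\beta\in\mathbb R^2$ be any frequency. A *$\beta$-state* is a measurable family $\mu=(\mu_\theta)_{\theta\in\mathbb T}$ of probability measures on matchings of $G$, such that $M-y$ has law $\mu_{\theta+\beta\cdot y}$ when $M$ has law $\mu_\theta$.

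Put $p_e(\theta)=\mu_\theta(e\in M)$. The slope of $\mu$ is that of $\int p\,d\theta$. For a square $Q\subset\mathbb Z^2$ let $E(Q)=E_1+Q$, and define
$$\mathcal F(\mu)=\sum_{e\in E_1}\int V_e\,p_e\,d\theta+\inf_Q\frac1{\#Q}\int \mathsf H\big(\mu_\theta|_{E(Q)}\big)\,d\theta ,$$
where $\mathsf H$ is Shannon entropy. By subadditivity, the infimum is also the limit over large squares.

The *surface tension* and the *free energy* are given by the Gibbs variational formulas
$$\sigma_\beta(s)=-\sup\{\mathcal F(\mu):\mu\text{ is a $\beta$-state of slope }s\},\qquad R_\beta(B)=\sup_{s\in N}\big(B\cdot s-\sigma_\beta(s)\big).$$
Both are convex. We write $\sigma=\sigma_\alpha$ and $R=R_\alpha$. Remark 5.3 identifies $\sigma$ with the limit defined by linear boundary conditions.

### 2.3 Convex functions

The Monge–Ampère measure of a convex function is $\mathrm{MA}(f)(X)=|\partial f(X)|$. We use three classical facts; see [Fig17].

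- The measure is weakly continuous under locally uniform convergence of $f$.
- Its absolutely continuous part has density $\det D^2f$.
- In the plane, $\mathrm{MA}(f)\ge c\,\mathrm{Leb}$ with $c>0$ implies that $f$ is strictly convex (Alexandrov).

**Lemma 2.1.** *Suppose that $\mathrm{MA}(f)\le\mathrm{Leb}$ and that $f$ is within $\delta$ of an affine function on a bounded convex set $H$. Then $\mathrm{MA}(f)(H)\le C|H|^{1/3}\delta^{2/3}$.*

*Proof.* This is clear if $|H|\le\delta$. Otherwise use John's theorem to make an area-preserving affine change of variables after which $H$ contains the disc $D(0,c|H|^{1/2})$. On $(1-t)H$ the slopes of $f$ lie in a disc of radius $C\delta/(t|H|^{1/2})$. Hence
$$\mathrm{MA}(f)(H)\le 2t|H|+C\delta^2/(t^2|H|).$$
Take $t=(\delta/|H|)^{2/3}$. ∎

## 3 The spectral curves of the approximants

### 3.1 Approximants

An *approximant* is a vector $\beta=(a_1,a_2)/q$ with $\gcd(a_1,a_2,q)=1$ and
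$$|\alpha-\beta|\le 2T^{-3},\qquad T=\sqrt q .$$
Its period lattice $\Lambda=\{y\in\mathbb Z^2:\beta\cdot y\in\mathbb Z\}$ has index $q$. The dual lattice is $\Lambda^*=\mathbb Z\beta+\mathbb Z^2=q^{-1}J\Lambda$.

All asymptotic notation refers to $T\to\infty$. A quantity is *negligible* if it is $O(T^{-A})$ for every $A$. Constants may depend on $G$, $V$, $\alpha$ and the compact sets in use.

**Lemma 3.1.** *For every large $X$ there is an approximant with $X^{1-o(1)}\le T\le X$. For every approximant, both vectors of a reduced basis of $\Lambda$ have length $T^{1+o(1)}$.*

*Proof.* Dirichlet's theorem gives a primitive triple with $q\le X^2$ and $|q\alpha-(a_1,a_2)|\le 2/X$. Condition (1.2) then forces $q\ge X^{2-o(1)}$.

For the second claim it suffices to show that every non-zero $v=k\beta+n\in\Lambda^*$ has length at least $T^{-1-o(1)}$. Given an integer $L$, choose $1\le j\le L$ with $jk\equiv k'\pmod q$ and $|k'|\le q/L$. If $k'=0$, then $L|v|\ge1$. Otherwise
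$$L|v|\ge\|k'\beta\|\ge c_\epsilon(q/L)^{-1/2-\epsilon}-2/(LT).$$
For $L=\lceil T^{4\epsilon}\rceil$ the right side is at least $c/T$. ∎

If (1.2) holds with $\epsilon=0$, we may take $L$ constant. In that case the lattices $T^{-1}\Lambda$ form a precompact family.

### 3.2 Harnack curves and their amoebas

Use the weights (1.1) with $\beta$ in place of $\alpha$. Let $\mathsf K(\xi)$, $\xi\in\mathbb C^2$, be the Kasteleyn matrix of $G/\Lambda$ in which the entry $\mathsf K_e(\xi)$ of the edge $e$ carries the extra factor $e^{\xi\cdot d(e)}$. Up to an exponential factor, its determinant is
$$P_\Lambda(\xi)=\sum_M\pm\,\mathrm{wt}_\theta(M)\,e^{q\,\xi\cdot s(M)} .$$
The sign depends only on the slope $s(M)\in\Lambda^*$. The amoeba is $\mathcal A_{\beta,\theta}=\{\operatorname{Re}\xi:P_\Lambda(\xi)=0\}$. The normalized Ronkin function $R_{\beta,\theta}(B)$ is the average of $q^{-1}\log|P_\Lambda(B+i\phi)|$ over $\phi$.

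**Fact 3.2** ([KOS06, Sections 3 and 5], [KO06, She05, PR04, Pas16]).

1. *$R_{\beta,\theta}(B)$ is the supremum, over $\Lambda$-invariant measures, of the mean log-weight plus the entropy (both per unit area) plus $B\cdot(\text{slope})$. It is convex and $C^1$.*
2. *The components of $\mathbb R^2\setminus\mathcal A_{\beta,\theta}$, called* holes*, are convex. On each of them $R_{\beta,\theta}$ is affine, and the slopes are distinct points of $\Lambda^*\cap N$.*
3. *$\mathrm{MA}(R_{\beta,\theta})=\pi^{-2}\,\mathrm{Leb}|_{\mathcal A_{\beta,\theta}}$.*
4. *Choose coordinates in which the lattice of exponents is $\mathbb Z^2$, and let $\bar u(x)$ be the $\phi$-average of $\log|P_\Lambda(x+i\phi)|$. After a fixed shift of $\phi$ by an element of $\pi\mathbb Z^2$, the zeros over a point $x$ of the amoeba are $\phi=\pm\pi J\nabla\bar u(x)$ modulo $2\pi$.*
5. *Up to a constant factor, $P_{\ell\Lambda}(\xi)=\prod_\zeta P_\Lambda(\xi+i\zeta)$, where $\zeta$ runs over the $\ell$-torsion points of the $\phi$-torus.*

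We write $F_\beta=R_{\beta,0}$ and $\mathcal A_\beta=\mathcal A_{\beta,0}$.

**Lemma 3.3.** *For all $\theta$, we have $|R_{\beta,\theta}-F_\beta|\le Cq^{-2}$ and $|R_\beta-F_\beta|\le Cq^{-2}$.*

*Proof.* Translations show that $R_{\beta,\theta}(B)$ has period $1/q$ in $\theta$. By Fact 3.2(1) it is a supremum of functions of $\theta$ with uniformly bounded second derivatives. If $\theta_0$ is a maximum point, it follows that $R_{\beta,\theta}\ge R_{\beta,\theta_0}-C(\theta-\theta_0)^2$. This gives the first bound.

A $\beta$-state is the same as a measurable choice of a $\Lambda$-invariant measure for each $\theta\in[0,1/q)$. Hence $R_\beta=\int R_{\beta,\theta}\,d\theta$, and the second bound follows. ∎

### 3.3 A hole selects one slope

Let $\mathbb P_{\ell,\theta,B}$ be the Boltzmann measure on $G/\ell\Lambda$ with weights $\mathrm{wt}_\theta(M)e^{\ell^2qB\cdot s(M)}$.

**Lemma 3.4.** *Let $B$ lie in a fixed bounded set, and let $\rho\le1$. Suppose that $D(B,2\rho)$ lies in a hole of $\mathcal A_{\beta,\theta}$ of slope $s$. If $\ell\le T$ and $\ell\rho T\ge T^{0.02}$, then $\mathbb P_{\ell,\theta,B}(s(M)\ne s)$ is negligible.*

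*Proof.* Over this disc, $P_\Lambda(\xi)e^{-q\xi\cdot s}$ has no zeros and its winding numbers vanish. It therefore has a holomorphic logarithm $\sum_{m\in J\Lambda}c_me^{m\cdot(\xi-B)}$.

On each torus $\operatorname{Re}\xi=B+x$, the real part of this logarithm is at most $Cq$ and has mean at least $-Cq$. Thus its Fourier coefficients satisfy
$$|c_me^{m\cdot x}+\bar c_{-m}e^{-m\cdot x}|\le Cq .$$
Taking $x=\pm\rho m/|m|$ gives $|c_m|\le Cqe^{-\rho|m|}$ whenever $\rho|m|\ge1$.

By Fact 3.2(5), $P_{\ell\Lambda}(B+i\phi)e^{-i\ell^2q\phi\cdot s}$ is a constant multiple of
$$\exp\Big(\ell^2\sum_{m\in\ell J\Lambda\setminus0}c_me^{im\cdot\phi}\Big).$$
The exponent is negligible by Lemma 3.1. Up to sign, the Fourier coefficients of this function are proportional to the partition functions of the different slopes. There are only polynomially many slopes, so the claim follows. ∎

## 4 Main results

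### 4.1 Two estimates

**Proposition 4.1.** *On every compact subset of $N^\circ$, $|\sigma_\beta-\sigma|\le T^{-12/7+o(1)}$.*

**Proposition 4.2.** *Let $B$ lie in a fixed bounded set, let $T$ be large, and put $\rho=T^{-1.02}$. If $D(B,4\rho)$ lies in a hole of $\mathcal A_\beta$, then the slope of that hole is $k\beta+n$ with $n\in\mathbb Z^2$ and $|k|\le T^{1.57}$.*

### 4.2 The amoeba

Set
$$\mathcal U=\partial\sigma(N^\circ),\qquad H_s=\partial\sigma(s),\qquad a_s=|H_s|,\qquad\mathcal A=\mathcal U\setminus\bigcup_{s\in\Gamma\cap N^\circ}H_s .$$

**Theorem 4.3.** *Assume (1.2). Then $\sigma$ is strictly convex on $N^\circ$, the set $\mathcal U$ is open, and the following hold.*

1. *$\mathrm{MA}(\sigma)=\pi^2\,\mathrm{Leb}+\sum_{s\in\Gamma\cap N^\circ}a_s\delta_s$ on $N^\circ$.*
2. *$\mathrm{MA}(R)=\pi^{-2}\,\mathrm{Leb}|_{\mathcal A}$ on $\mathcal U$, and $|\mathcal A|=\pi^2|N|$.*
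3. *For compact $\mathcal C\subset\mathcal U$, we have $|(\mathcal A_\beta\triangle\mathcal A)\cap\mathcal C|\le CT^{-1/60}$.*
4. *For compact $\mathcal S\subset N^\circ$, the sum of $a_s$ over $s\in\Gamma\cap\mathcal S$ with $|k(s)|>K$ is at most $CK^{-1/100}$.*

*Proof.* **Step 1: passing to the free energy.** By Fact 3.2(3), the Legendre transform of $F_\beta$ has Monge–Ampère measure at least $\pi^2\,\mathrm{Leb}$ on $N^\circ$. It converges to $\sigma$ by Lemma 3.3 and Proposition 4.1. Hence $\mathrm{MA}(\sigma)\ge\pi^2\,\mathrm{Leb}$, and $\sigma$ is strictly convex. Consequently $\mathcal U$ is open and $\nabla R:\mathcal U\to N^\circ$ is a continuous surjection. By the definition of $\mathrm{MA}$,
$$\mathrm{MA}(\sigma)=(\nabla R)_*\mathrm{Leb}|_{\mathcal U},\qquad \mathrm{Leb}|_{N^\circ}=(\nabla R)_*\mathrm{MA}(R)|_{\mathcal U}. \tag{4.1}$$

Fix a closed square $\mathcal C\subset\mathcal U$. Choose a compact convex set $\mathcal S\subset N^\circ$ whose interior contains $\nabla R(\mathcal C)$. For $B$ near $\mathcal C$, the values of $B\cdot s-\sigma(s)$ on $\partial\mathcal S$ lie uniformly below its maximum. By concavity, the suprema defining $R(B)$ and $R_\beta(B)$ are therefore both attained in $\mathcal S$ when $T$ is large. Thus
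$$|F_\beta-R|\le\delta:=T^{-1.71}\quad\text{near }\mathcal C. \tag{4.2}$$

Comparing derivatives with difference quotients gives
$$|\partial_iF_\beta-\partial_iR|(B)\le r^{-1}\big(R(B+r\mathbf e_i)+R(B-r\mathbf e_i)-2R(B)+4\delta\big).$$
We integrate this with $r=\sqrt\delta$ and obtain
$$\int_{\mathcal C}|\nabla F_\beta-\nabla R|\le C\sqrt\delta=CT^{-0.855}. \tag{4.3}$$

**Step 2: thin holes.** A *piece* is the intersection of a hole of $\mathcal A_\beta$ with $\mathcal C$. Call it *thick* if it contains a disc of radius $4\rho$, where $\rho=T^{-1.02}$, and *thin* otherwise.

Let $v$ belong to a reduced basis of $\Lambda$. Along a line parallel to $v$, the function $v\cdot\nabla F_\beta$ is non-decreasing, and it is an integer on each hole. Distinct holes give distinct integers. Otherwise their affine functions would agree on the line. One of these functions dominates the other throughout its own open hole, so they would coincide.

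Each such line therefore meets at most $C|v|$ holes. Projecting along the two basis vectors shows that the pieces have total perimeter at most $T^{1+o(1)}$. The area of a convex set is at most its inradius times its perimeter. Hence the thin pieces have total area at most $T^{-0.02+o(1)}$.

Let $\mathcal G_\beta$ be the set of points of thick pieces at which $|\nabla F_\beta-\nabla R|\le T^{-0.83}$. By (4.3),
$$|\mathcal C\setminus(\mathcal A_\beta\cup\mathcal G_\beta)|\le T^{-0.02+o(1)}. \tag{4.4}$$
For $B\in\mathcal G_\beta$ write $\nabla F_\beta(B)=k\beta+n$ as in Proposition 4.2, and set $\gamma_\beta(B)=k\alpha+n\in\Gamma$. Then
$$|\gamma_\beta(B)-\nabla R(B)|\le2T^{-0.83}. \tag{4.5}$$

**Step 3: two approximants.** Let $\beta'$ be an approximant with $T'=T^{1+o(1)}$. By Proposition 4.2 there are at most $CT^{1.57}$ thick pieces for $\beta$. By (4.2), $F_{\beta'}$ is within $T^{-1.71+o(1)}$ of an affine function on each of them. Fact 3.2(3), Lemma 2.1 and Hölder's inequality give
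$$|\mathcal A_{\beta'}\cap\mathcal G_\beta|\le C\big(T^{1.57}\,T^{-1.71+o(1)}\big)^{2/3}\le T^{-0.09}. \tag{4.6}$$
The same bound holds with $\beta$ and $\beta'$ exchanged.

On $\mathcal G_\beta\cap\mathcal G_{\beta'}$, the element $\gamma_\beta-\gamma_{\beta'}\in\Gamma$ has label at most $T^{1.57+o(1)}$ and length at most $T^{-0.83+o(1)}$. By (1.2), a non-zero element with such a label has length at least $T^{-0.785-o(1)}$. Hence
$$\gamma_\beta=\gamma_{\beta'}\quad\text{on }\mathcal G_\beta\cap\mathcal G_{\beta'}. \tag{4.7}$$

**Step 4: the limit.** Starting from $\beta_0=\beta$, choose approximants $\beta_j$ with $T_j=(2^jT)^{1-o(1)}$. The bounds (4.4) and (4.6) are summable along this sequence. So the sets $\mathcal A_{\beta_j}\cap\mathcal C$ converge in measure to a set $\mathcal A'$. By weak continuity, $\mathrm{MA}(R)=\pi^{-2}\,\mathrm{Leb}|_{\mathcal A'}$ inside $\mathcal C$. In particular, $\mathcal A'$ does not depend on $\beta$, up to a null set.

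Outside a set of area $CT^{-1/60}$, each $B\in\mathcal C$ lies either in all the sets $\mathcal A_{\beta_j}$ or in all the sets $\mathcal G_{\beta_j}$. In the second case, (4.5) and (4.7) give
$$\nabla R(B)=\gamma_\beta(B)\in\Gamma,\qquad |k(\nabla R(B))|\le T^{1.57}. \tag{4.8}$$
Letting $T\to\infty$, we see that $\nabla R\in\Gamma$ almost everywhere on $\mathcal C\setminus\mathcal A'$. Conversely, $\mathrm{MA}(R)$ does not charge $\{\nabla R\in\Gamma\}$, because $\Gamma$ is countable. Thus $\mathcal A'=\mathcal A\cap\mathcal C$ up to a null set.

This proves (3), and together with (4.1) it proves (1) and (2). For (4), cover the compact set $\partial\sigma(\mathcal S)$ by finitely many squares and apply (4.8) with $K^{1-o(1)}\le T^{1.57}\le K$. ∎

### 4.3 The height change

By Theorem 4.3(2), for almost every $B\in\mathcal A$ the matrix $A(B)=(D^2R(B))^{-1}$ exists and has determinant $\pi^2$.

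**Theorem 4.4.** *Let $M$ have law $\mathbb P_{1,0,B}$ on $G/\Lambda$.*

1. *Let $T\to\infty$ along approximants for which the lattices $T^{-1}\Lambda$ form a precompact family. Consider the law on $\Lambda^*$ proportional to*
$$\exp\Big(-\frac q2\,\big(s-\nabla F_\beta(B)\big)\cdot A(B)\big(s-\nabla F_\beta(B)\big)\Big).$$
*Its total variation distance from the law of $s(M)$ tends to zero in measure, as a function of $B\in\mathcal A$.*
2. *If $B$ is in the interior of $H_{k\alpha+n}$, then $s(M)=k\beta+n$ outside an event of negligible probability.*

*Proof.* For (2), take a small square around $B$. By (4.8), the hole of slope $k\beta+n$ covers all but a vanishing fraction of it. Being convex, this hole contains a fixed disc around $B$. Now apply Lemma 3.4 with $\ell=1$. We prove (1) in two steps.

**Step 1: strong convergence of Hessians.** Almost every $B_0\in\mathcal A$ is a density point of $\mathcal A$ and a Lebesgue point of the matrix-valued measure $D^2R$. Fix such a point, put $A=A(B_0)$, and let $X=A^{1/2}D^2F_\beta A^{1/2}$.

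Let $T\to\infty$ and then $r\to0$. By weak convergence, the mean of $\operatorname{tr}X$ over $D(B_0,r)$ is at most $2+o(1)$. By Theorem 4.3(3), $\mathcal A_\beta$ covers a fraction $1-o(1)$ of this disc. Almost everywhere on $\mathcal A_\beta$ we have $\det X=1$. There $t=\operatorname{tr}X-2$ is non-negative and $|X-I|\le C(t+\sqrt t)$. It follows that the measure $X-I\,\mathrm{Leb}$ has total variation $o(r^2)$ on the disc.

Cover most of $\mathcal A$ by finitely many disjoint discs of this kind, and apply Fubini's theorem. The contribution from outside each disc vanishes in the limit, since $F_\beta$ is uniformly Lipschitz. We find that for every $c>0$,
$$T^2\int e^{-cT|B'-B|}\,\big|D^2F_\beta-A(B)^{-1}\mathrm{Leb}\big|(dB')\longrightarrow0 \tag{4.9}$$
in measure on $\mathcal A$. Passing to subsequences, we may fix $B$ at which (4.9) holds for all $c$.

**Step 2: the limiting polynomial.** Let $s_0\in\Lambda^*$ be a point nearest to $\nabla F_\beta(B)$. Replace $\xi$ by $B+\xi/T$ in $P_\Lambda$ and divide by a monomial, so that the exponents become $m=T(s-s_0)$. By precompactness, a convergent sequence of area-preserving linear changes of variables makes the lattice of exponents $\mathbb Z^2$. Call the resulting polynomial $P_T$, and keep the letter $A$ for the transformed matrix.

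Put $u_T=\log|P_T|$, normalized so that its $\phi$-average $\bar u_T$ vanishes at $0$. By (4.9), along a subsequence,
$$\bar u_T(x)\to\bar u(x)=b\cdot x+\tfrac12x\cdot A^{-1}x$$
locally in $C^1$, where $b$ is the limit of $\nabla\bar u_T(0)$.

The Laplacian $\Delta u_T$ on $\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)^2$ is a positive measure on the zero set of $P_T$. It is symmetric under $\phi\mapsto-\phi$, and its $\phi$-average is $\Delta\bar u_T$. By Fact 3.2(4), it is obtained by dividing $\Delta\bar u_T$ equally between the two graphs $\phi=\pm\pi J\nabla\bar u_T(x)$.

Let $\mathcal E$ be the fundamental solution of $\Delta$ with its $\phi$-average removed. This kernel is locally integrable, bounded above, and exponentially decaying in $x$. Since $u_T$ is tempered, $u_T-\bar u_T=\mathcal E*\Delta u_T$. So (4.9) implies that $u_T$ is locally bounded above and converges in $L^1_{\rm loc}$. By Montel's theorem, a subsequence of $P_T$ converges locally uniformly to an entire function $P\not\equiv0$, and $\log|P|-\bar u$ is given by the same convolution formula.

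For $m\in\mathbb Z^2$, the limiting measure is invariant under translation of $(x,\phi)$ by $(Am,\pi Jm)$. Therefore $\log|P|-\bar u$ is invariant too, and
$$P(\xi+Am+i\pi Jm)=\omega_m\,e^{m\cdot\xi+b\cdot Am+\frac12m\cdot Am}\,P(\xi),\qquad|\omega_m|=1 .$$
Let $Z_m$ be the modulus of the coefficient of $e^{m\cdot\xi}$ in $P$. Comparing this coefficient on the two sides gives
$$Z_m=Z_0\,e^{b\cdot Am-\frac12m\cdot Am}\ \propto\ e^{-\frac12(m-b)\cdot A(m-b)} .$$
By Cauchy's estimates, the coefficients of $P_T$ converge to those of $P$ in $\ell^1$. Their moduli are proportional to the probabilities of the slopes, which proves (1). ∎

### 4.4 Strong coupling

**Proposition 4.5.** *Let $D$ be an open disc with closure in $N^\circ$. There are trigonometric polynomials $V_e$ and $c>0$ such that the model with potential $\lambda V$ satisfies $\sum_{s\in\Gamma\cap D}a_s\ge c\lambda^2$ for all large $\lambda$.*

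*Proof.* Choose $s=k\alpha+n\in D$ with $k\neq0$, and an admissible $u_0$ of slope $s$ with $p(u_0)$ periodic. The height functions $\lfloor u_0+k\theta\rfloor$ define an $\alpha$-state of slope $s$, with marginals $\chi_e(\theta)\in\{0,1\}$. For any state with marginals $p$ and slope $s'$, (2.1) gives
$$\sum_{e\in E_1}\int\chi_e(\chi_e-p_e)=\frac12\sum_{e\in E_1}\int|\chi_e-p_e|\ge c|s-s'| .$$
Take $V$ close to $\chi$ in $L^1$. The entropy is bounded, so $\sigma(s')-\sigma(s)\ge c\lambda$ for $s'\in\partial D$ and large $\lambda$. Hence $\partial\sigma(D)$ contains a disc of radius $c\lambda$. Apply Theorem 4.3(1). ∎

## 5 Continuity in the frequency

We transplant a state from one frequency to another, square by square. A concavity property lets us glue the squares by matching only their mean heights.

### 5.1 Concavity in the boundary values

Let $Q$ be a square of side $n$, and consider the faces adjacent to $E(Q)$. A face is *interior* if all its edges lie in $E(Q)$; the others are *boundary faces*. For integer boundary values $h$, let $\Phi_Q(h)$ be the logarithm of the total weight of the integer extensions that are admissible on $E(Q)$. For real $u$ set
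$$\widehat\Phi_Q(u)=\int_0^1\Phi_Q(\lfloor u+t\rfloor)\,dt .$$

**Lemma 5.1.** *The function $\widehat\Phi_Q$ is concave. If a random matching with law $\nu$ has mean height $\bar h$, then*
$$\widehat\Phi_Q(\bar h)\ge\mathsf H(\nu|_{E(Q)})+\mathbb E_\nu\log\mathrm{wt}(M\cap E(Q))-Cn. \tag{5.1}$$

*Proof.* The weight is the exponential of an affine function of the heights. The four functions theorem [AD78] therefore gives
$$\Phi_Q(h\vee h')+\Phi_Q(h\wedge h')\ge\Phi_Q(h)+\Phi_Q(h').$$
Also $\Phi_Q(h+1)=\Phi_Q(h)$. These two properties say that $-\Phi_Q$ is L-convex. The piecewise linear Lovász extension of an L-convex function, here $-\widehat\Phi_Q$, is convex [Mur03, Chapter 7].

The boundary heights, modulo constants, have entropy at most $Cn$. Conditioning on them bounds the first two terms on the right of (5.1) by $\mathbb E\,\Phi_Q(h)+Cn$. Now use Jensen's inequality. ∎

### 5.2 Transplanting a state

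For a frequency $\alpha$ and an integer $K\geq1$ put
$$W(\alpha,K)=1+\Big(\sum_{k=1}^K\|k\alpha\|^{-2}\Big)^{1/2}.$$
In the next lemma $\alpha$ and $\beta$ are arbitrary, and $C$ does not depend on them.

**Lemma 5.2.** *Let $\mathcal S\subset N^\circ$ be compact, $\eta=|\alpha-\beta|>0$ and $W=W(\alpha,K)$. If $n$ is an integer with $W\le n$ and $CKn\eta\le1$, then on $\mathcal S$*
$$\sigma_\beta\le\sigma_\alpha+C\big(K^{-2}+n^{-1}+n^2\eta^2+\eta KW\big).$$

*Proof.* Let $\mu$ be an $\alpha$-state of slope $s\in\mathcal S$. Choose $u_0$ of slope $s$ with $p(u_0)$ periodic and $p_e(u_0)\ge\kappa$ for all $e$, where $\kappa=\kappa(\mathcal S)>0$.

**Step 1: smoothing.** Convolve a Jackson kernel of degree at most $K$ with the periodization of $\frac K2e^{-K|t|}$. The result $\psi$ is an even probability density on $\mathbb T$ and a trigonometric polynomial of degree at most $K$. Its second moment is $O(K^{-2})$, and $\psi(\theta+t)\ge e^{-K|t|}\psi(\theta)$.

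The family $\nu_\theta=\int\psi(t)\mu_{\theta-t}\,dt$ is an $\alpha$-state of slope $s$. Its entropy is at least that of $\mu$, and $V*\psi=V+O(K^{-2})$. Hence $\mathcal F(\nu)\ge\mathcal F(\mu)-CK^{-2}$. Its marginals $\tilde p=\psi*p$ satisfy
$$\tilde p_e(\theta+t)\ge e^{-K|t|}\,\tilde p_e(\theta). \tag{5.2}$$

For $0<|k|\le K$, the $k$th Fourier mode $\tilde p^{(k)}$ of the marginals is a divergence-free flow. Translation by $y$ multiplies it by $e^{2\pi ik\alpha\cdot y}$. This character is non-trivial, so the flow has a unique primitive on the faces that transforms in the same way. Comparing a face with its unit translates bounds this primitive by $C|\tilde p^{(k)}|/\|k\alpha\|$.

We sum over $k$ using Cauchy–Schwarz and Parseval. Up to a constant, the mean height of $\nu_\theta$ is
$$\bar h_\theta(f+y)=u_0(f+y)+g_f(\theta+\alpha\cdot y),\qquad |g_f|\le CW,\quad|g_f'|\le CKW .$$
Here $f$ ranges over a fundamental set of faces, and the last bound is Bernstein's inequality.

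**Step 2: a profile with frequency $\beta$.** Put $\tau=C_1\eta KW$ and
$$u_\theta(f+y)=u_0(f+y)+(1-\tau)\,g_f(\theta+\beta\cdot y).$$
Across one edge, replacing $\alpha$ by $\beta$ changes the increment of $g$ by $O(\eta KW)$. For large $C_1$ this error is absorbed by $\tau p(u_0)$. Therefore
$$p_{e+y}(u_\theta)\ge(1-\tau)\,\tilde p_e(\theta+\beta\cdot y). \tag{5.3}$$
In particular $u_\theta$ is admissible.

Let $Q$ be a square of side $n$ with center $y_Q$, and set $u_Q=\bar h_{\theta+(\beta-\alpha)\cdot y_Q}$. Put $\varepsilon=C_2Kn\eta\le1$, with $C_2$ large. By (5.2), (5.3) and $W\le n$, on $Q$ we have
$$p(u_\theta)\ge(1-\varepsilon)\,p(u_Q),\qquad|u_\theta-u_Q|\le C\varepsilon W .$$
So we may write
$$u_\theta=(1-\varepsilon)u_Q+\varepsilon w, \tag{5.4}$$
where $w$ is admissible on $E(Q)$ and $|w-u_0|\le CW$.

**Step 3: the cost of a square.** From now on $\widehat\Phi$ refers to the weights with frequency $\beta$ and phase $\theta$. Let $Q'\subseteq Q$ be a concentric square, and apply (5.1) to $\nu_{\theta+(\beta-\alpha)\cdot y_Q}$. After integration in $\theta$, the cell $y$ contributes the log-weight
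$$\sum_e\int V_e\big(\theta+(\beta-\alpha)\cdot(y-y_Q)\big)\,\tilde p_e(\theta)\,d\theta .$$
The first-order terms in $\beta-\alpha$ cancel in the sum over $y\in Q'$. Hence
$$\int\widehat\Phi_{Q'}(u_Q)\,d\theta\ge\#Q'\,\big(\mathcal F(\nu)-Cn^2\eta^2\big)-Cn. \tag{5.5}$$

We next connect $w$ to $u_Q$ across a corridor of width $O(W)$. Let $r(f)$ be the distance from $f$ to $\partial Q$. Set $r_0=C_3W$ and $\varphi=c\,(|r-r_0|-C_0)_+$. Here $C_0$ bounds the change of $r$ across an edge, and $c$ is so small that $u_0\pm\varphi$ are admissible. Define
$$w'=\begin{cases}\operatorname{median}(u_0-\varphi,\ w,\ u_0+\varphi),&r\le r_0,\\ \operatorname{median}(u_0-\varphi,\ u_Q,\ u_0+\varphi),&r\ge r_0.\end{cases}$$
Both expressions equal $u_0$ where $|r-r_0|\le C_0$, so $w'$ is admissible.

For large $C_3$, the function $w'$ equals $w$ on the boundary faces. It also equals $u_Q$ on a concentric square $Q'$ with $\#(Q\setminus Q')\le CnW$. Fixing the heights outside $Q'$ to be $\lfloor w'+t\rfloor$ gives
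$$\widehat\Phi_Q(w)\ge\widehat\Phi_{Q'}(u_Q)-CnW .$$
If the corridor does not fit in $Q$, this bound holds trivially with $Q'=\emptyset$.

We combine this with (5.4), (5.5) and concavity. Since $\varepsilon W/n=C_2\eta KW$,
$$n^{-2}\int\widehat\Phi_Q(u_\theta)\,d\theta\ge\mathcal F(\mu)-C\big(K^{-2}+n^{-1}+n^2\eta^2+\eta KW\big). \tag{5.6}$$

**Step 4: the new state.** Tile $\mathbb Z^2$ by squares of side $n$ with a uniformly random offset, and choose $t\in[0,1]$ uniformly. Set $h=\lfloor u_\theta+t\rfloor$ on all boundary faces. Fill in the squares independently with their Boltzmann measures.

Since $u_\theta(\cdot+y)=u_{\theta+\beta\cdot y}+s\cdot y$, this defines a $\beta$-state. Its slope is $s$ because $h-u_0$ is bounded. Conditioning on $t$ and the offset only lowers the entropy, so the value of $\mathcal F$ on this state is at least the left side of (5.6). Taking the supremum over $\mu$ completes the proof. ∎

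*Proof of Proposition 4.1.* Take $K=\lceil T^{6/7}\rceil$ and $n=K^2$. By (1.2), the points $k\alpha$ with $|k|\le K$ are $K^{-1/2-o(1)}$-separated modulo $\mathbb Z^2$. The same holds for the points $k\beta$, because $\eta\le2T^{-3}$. Summing over dyadic annuli shows that $W(\alpha,K)$ and $W(\beta,K)$ are at most $K^{1/2+o(1)}$.

We have $Kn\eta=O(T^{-3/7})$, so Lemma 5.2 applies in both directions. Each of its four error terms is at most $T^{-12/7+o(1)}$. ∎

**Remark 5.3.** Take $\beta=\alpha$. Step 4 with $u_\theta=u_0$ gives $n^{-2}\int\widehat\Phi_Q(u_0)\,d\theta\le-\sigma(s)$. Step 3 with $w=u_0$ gives the reverse inequality as $n\to\infty$ and then $K\to\infty$. So $\sigma$ is the surface tension defined by linear boundary conditions.

## 6 The labels of the holes

We prove Proposition 4.2. Let $s$ be the slope of the hole of $\mathcal A_\beta$ that contains $D(B,4\rho)$.

### 6.1 Varying the phase

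By Lemma 3.3, for every $\theta$ the gradient of $R_{\beta,\theta}$ on $D(B,3\rho)$ is within $Cq^{-2}/\rho=CT^{-2.98}$ of $s$. By Fact 3.2(3), $\mathcal A_{\beta,\theta}$ therefore covers an area $o(\rho^2)$ of this disc. By Lemma 3.1, the only point of $\Lambda^*$ that close to $s$ is $s$ itself. So the rest of the disc lies in the hole of slope $s$. This hole is convex, and thus it contains $D(B,2\rho)$.

Lemma 3.4 now shows that
$$\mathbb P_{\ell,\theta,B}(s(M)\ne s)\ \text{ is negligible, uniformly in }\theta\text{ and }T^{0.04}\le\ell\le T. \tag{6.1}$$

Fix such $\theta$ and $\ell$, and put $q_\ell=\ell^2q$. Let $M,M'$ be independent samples from $\mathbb P_{\ell,\theta,B}$. Their superposition $\mathcal L=M+M'$ consists of doubled edges and disjoint loops. Given $\mathcal L$, the two ways of dividing a loop between $M$ and $M'$ are equally likely, independently for different loops.

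Call $\mathcal L$ *good* if all its loops are contractible and $M$ has slope $s$. Switching a non-contractible loop changes the slope of $M$. Hence
$$\mathbb P(\mathcal L\text{ is not good})\le2\,\mathbb P(s(M)\ne s),$$
which is negligible.

### 6.2 Areas of double-dimer loops

Let $\mathrm{Ar}(\gamma)$ be the area enclosed by a contractible loop $\gamma$, and put
$$I_\ell=\frac1{q_\ell}\,\mathbb E\Big[1_{\rm good}\sum_{\gamma\in\mathcal L}\mathrm{Ar}(\gamma)^2\Big].$$

**Lemma 6.1.** *Up to a negligible error, $I_\ell$ does not depend on $\ell\in[T^{0.04},T]$. Consequently $I_\ell\le T^{3.13}$ throughout this range.*

*Proof.* Let $\mathsf K(\xi)$ be the Kasteleyn matrix of $G/\ell\Lambda$. For edges $e=wb$ and $e'=w'b'$ of this graph set
$$\Psi_{e,e'}(\xi,t)=\mathsf K_e(\xi)\,\mathsf K_{e'}(\xi)\,\mathsf K(\xi+t\mathbf e_1)^{-1}_{bw'}\,\mathsf K(\xi-t\mathbf e_1)^{-1}_{b'w}.$$
Let $I$ be the average over $\phi$ of
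$$\frac1{4q_\ell}\sum_{e,e'}d_2(e)\,d_2(e')\,\partial_t^2\Psi_{e,e'}(B+i\phi,0).$$
We evaluate $I$ in two ways.

*In the plane.* Since $B\notin\mathcal A_{\beta,\theta}$, the Kasteleyn operator of $G$ with field $B$ has an exponentially decaying inverse $\mathsf C$. Moreover,
$$\mathsf K(B+\zeta)^{-1}_{bw}=\sum_{y\in\ell\Lambda}\mathsf C(b+y,w)\,e^{\zeta\cdot(x(w)-x(b+y))}$$
when $\operatorname{Re}\zeta$ is small. Write $x(e)$ for the rotated midpoint of $e$. Averaging over $\phi$ yields
$$I=\frac1q\sum_{e\in E/\Lambda}\ \sum_{e'\in E}d_2(e)d_2(e')\,\mathsf K_e(B)\mathsf K_{e'}(B)\,\mathsf C(b,w')\,\mathsf C(b',w)\,\big(x_1(e')-x_1(e)\big)^2 .$$
This does not depend on $\ell$.

*On the torus.* By Cramer's rule, $\Psi_{e,e'}$ has denominator $\det\mathsf K(\xi+t\mathbf e_1)\det\mathsf K(\xi-t\mathbf e_1)$. Its numerator is
$$\sum_{M_1,M_2}\pm\,\mathrm{wt}(\mathcal L)\,e^{\xi\cdot d(\mathcal L)}\,e^{t(d_1(M_1)-d_1(M_2))},\qquad\mathcal L=M_1+M_2+e+e'. \tag{6.2}$$
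Here $M_1$ covers all vertices except $b,w'$, and $M_2$ covers all vertices except $b',w$. We extend $d$ additively to sets of edges.

The multigraph $\mathcal L$ has degree two everywhere, so it is a superposition of two matchings. Suppose that $e\ne e'$. Then $e$ and $e'$ lie on the same loop. Indeed, if $b\neq b'$, the alternating path of $M_1+M_2$ starting at $b$ can only end at $w'$ or $b'$. The division of this loop between $M_1$ and $M_2$ is forced. In all cases, a given $\mathcal L$ arises from at most as many pairs $(M_1,M_2)$ as pairs $(M,M')$.

The terms of (6.2) with $\mathcal L$ not good are therefore negligible relative to the square of the partition function. By (6.1), the denominator can be replaced by the square of the slope-$s$ part of $\det\mathsf K(\xi)$, which does not depend on $t$. Both estimates hold for complex $|t|\le1/q_\ell$, so they may be differentiated.

Now let $\mathcal L$ be good. A contractible loop not containing $e$ contributes nothing to $d(M_1)-d(M_2)$. Lifting the loop through $e$ and $e'$ to the plane gives
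$$d(M_1)-d(M_2)=x(w')+x(b')-x(w)-x(b)=2\big(x(e')-x(e)\big).$$
For $e=e'$ the difference is zero. So the factor in (6.2) that depends on $t$ is determined by $\mathcal L$, $e$ and $e'$.

The signs can be read off at $t=0$. For $e\ne e'$, Jacobi's identity says that the numerator then equals
$$\partial_e\det\mathsf K\;\partial_{e'}\det\mathsf K-\det\mathsf K\;\partial_e\partial_{e'}\det\mathsf K,$$
where $\partial_e$ is the derivative with respect to the log-weight of $e$. This is an identity of polynomials in the edge weights. Up to the common sign of the squared slope-$s$ terms, the signed count of pairs $(M_1,M_2)$ giving a good $\mathcal L$ is thus
$$-\frac12\sum_{M+M'=\mathcal L}\epsilon_e\,\epsilon_{e'},\qquad\epsilon_e=1_{e\in M}-1_{e\in M'} .$$

The vectors $\epsilon_ed(e)$, $e\in\gamma$, are the oriented sides of the rotated loop. Hence $\sum_\gamma\epsilon_ed_2(e)=0$ and $\sum_\gamma\epsilon_ed_2(e)x_1(e)=\pm\mathrm{Ar}(\gamma)$. It follows that
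$$-\frac12\sum_{e,e'\in\gamma}\epsilon_e\epsilon_{e'}\,d_2(e)d_2(e')\,\big(x_1(e')-x_1(e)\big)^2=\mathrm{Ar}(\gamma)^2 .$$
So $I-I_\ell$ is negligible, which proves the first claim.

For the bound take $\ell=\lceil T^{0.04}\rceil$. Every contractible loop encloses an area at most $q_\ell$. In a good configuration some face lies outside all the loops, and a dual path to it crosses every loop surrounding its starting point. So each face is surrounded by at most $\ell T^{1+o(1)}$ loops. Therefore $\sum_\gamma\mathrm{Ar}(\gamma)\le q_\ell\,\ell T^{1+o(1)}$, and
$$I_\ell\le q_\ell\,\ell\,T^{1+o(1)}=T^{3.12+o(1)}.\qquad ∎$$

### 6.3 Proof of Proposition 4.2

Take $\ell=\lfloor T\rfloor$. Let $\mathbb E_\theta$ denote expectation under $\mathbb P_{\ell,\theta,B}$ conditioned on slope $s$. With $c_f$ the centroid of the face $f$, define
$$Y(M)=\exp\Big(\frac{2\pi i}{q_\ell}\sum_f|f|\,\big(h_M(f)-s\cdot c_f\big)\Big),\qquad\Upsilon(\theta)=\mathbb E_\theta Y .$$
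The sum runs over the faces of $G/\ell\Lambda$. Their areas add up to $q_\ell$, so $Y$ does not depend on the integer constant in $h_M$. Since $Y(M-y)=e^{2\pi is\cdot y}Y(M)$,
$$\Upsilon(\theta+\beta\cdot y)=e^{2\pi is\cdot y}\,\Upsilon(\theta),\qquad y\in\mathbb Z^2. \tag{6.3}$$

For a good pair, $Y(M)/Y(M')=\exp\big(2\pi i\,q_\ell^{-1}\sum_\gamma\pm\mathrm{Ar}(\gamma)\big)$, and the signs are independent and uniform given $\mathcal L$. Lemma 6.1 gives
$$\operatorname{Var}_\theta Y=1-|\Upsilon(\theta)|^2=\tfrac12\,\mathbb E\,|Y(M)-Y(M')|^2\le CT^{3.13}/q_\ell=o(1). \tag{6.4}$$
In particular $\Upsilon$ does not vanish. Write its argument as $2\pi(k\theta+\vartheta(\theta))$, where $k\in\mathbb Z$ and $\vartheta$ is continuous and periodic. By (6.3),
$$(k\beta-s)\cdot y+\vartheta(\theta+\beta\cdot y)-\vartheta(\theta)$$
is an integer, and by continuity it does not depend on $\theta$. Integrating over $\theta$ shows that $s-k\beta\in\mathbb Z^2$.

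It remains to bound $k$. Let $\mathcal D=\partial_\theta\log\mathrm{wt}_\theta(M)$, and let $Z(\theta)$ be the partition function of slope $s$. Then
$$(\log Z)''=\operatorname{Var}_\theta\mathcal D+\mathbb E_\theta\,\partial_\theta\mathcal D .$$
The left side integrates to zero over $\mathbb T$, and $|\partial_\theta\mathcal D|\le Cq_\ell$. Hence $\int\operatorname{Var}_\theta\mathcal D\,d\theta\le Cq_\ell$. Finally, $\Upsilon'=\operatorname{Cov}_\theta(Y,\mathcal D)$. By (6.4) and Cauchy–Schwarz,
$$2\pi|k|\le\int\Big|\frac{\Upsilon'}{\Upsilon}\Big|\,d\theta\le2\int\big(\operatorname{Var}_\theta Y\,\operatorname{Var}_\theta\mathcal D\big)^{1/2}\,d\theta\le CT^{1.565}.$$
Thus $|k|\le T^{1.57}$ for large $T$. ∎
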